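# Large power divisors of polynomial values: power-free values, Schinzel's conjecture, and square products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible polynomial of degree $d$ takes $k$-free values with the expected density when $k\ge(\tfrac14+o(1))d$. The previous range was $k\ge(3d+1)/4$. The same method shows, in every degree $d\ge4$, that the squarefree part of the value at $n$ almost always exceeds $n^{1.03}$. We use this to prove Schinzel's conjecture on fields generated by values of algebraic functions, and the Weak Diversity Conjecture of Bilu and Luca. We also find the order of magnitude of the number of solutions of $P(n_1)\cdots P(n_{2h})=\square$ for every separable $P$ of degree at least two.

## 1. Introduction

Wang and Xu [WX] proved that almost all solutions of $\prod P(x_i)=\prod P(y_i)$ are trivial when $P$ has two distinct roots. This gives the even moments in the Steinhaus model for Chowla's conjecture. The Liouville function takes the values $\pm1$, and the corresponding model leads instead to
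$$P(n_1)\cdots P(n_r)=\square .$$
Here one meets an old obstacle: the values of a polynomial of high degree might usually be divisible by very large powers. We prove two estimates for such divisors, and apply them to this equation and to two older problems.

Throughout, $\rho(q)$ is the number of roots modulo $q$ of the polynomial under discussion. For separable polynomials, $\rho(p^j)\ll1$ and $\rho(q)\ll q^\varepsilon$ (see [WX, Lemma 2.1]). Implied constants may depend on all fixed data.

### Power-free values

Let $F\in\mathbb Z[x]$ be irreducible over $\mathbb Q$, of degree $d$. It is conjectured that, for every $k\ge2$, the integers $n$ with $F(n)$ $k$-free have density $\prod_p(1-\rho(p^k)p^{-k})$. This is known in the following ranges:

- $k\ge d$ (Ricci) and $k=d-1$ (Hooley [Ho], with a power saving by Reuss [Re]);
- $k\ge(\sqrt2-\frac12)d$ (Nair [Na]);
- $k\ge(3d+2)/4$ (Heath-Brown [HB1]);
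- $k\ge(3d+1)/4$ (Browning [Br], using work of Salberger).

For the special polynomials $x^d+c$, Heath-Brown [HB3] reached $k\ge(5d+3)/9$. The full conjecture follows from $abc$ [Gr].

**Theorem A.** *Let $d\ge3$ and $2\le k\le d$. Suppose that*
$$\text{(i)}\quad k\ge \frac d4+\frac12\log^2(4d),\qquad\text{or}\qquad \text{(ii)}\quad \frac{4d}{d-1}+\sum_{i=3}^{d+1}(4k)^{1/i}<4k .$$
*Then, for some $\delta=\delta(d,k)>0$,*
$$\#\{n\le N: F(n)\text{ is $k$-free}\}=N\prod_p\Big(1-\frac{\rho(p^k)}{p^k}\Big)+O(N^{1-\delta}).$$

Condition (ii) already gives new cases for small $k$. The table shows the largest degree covered.

| $k$ | 4 | 5 | 6 | 7 | 8 | 10 | $k\to\infty$ |
|---|---|---|---|---|---|---|---|
| [Ho], [Br] | 5 | 6 | 7 | 9 | 10 | 13 | $\sim4k/3$ |
| Theorem A | 7 | 10 | 12 | 15 | 18 | 24 | $\sim4k$ |

I also recall a 2026 announcement by OpenAI of the case $k=d-2$, $d\ge4$, using factorization in the number field and a $p$-adic determinant argument. I have not checked it, and nothing here depends on it. Theorem A goes beyond that range for every $k\ge4$, but does not include $(d,k)=(4,2)$ or $(5,3)$.

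### Values that are nearly powers

For each $s$, the equation $F(n)=sm^2$ has $O(N^\varepsilon)$ solutions with $n\le N$. Summing over $|s|\le S$ gives $O(N^\varepsilon S)$, which says nothing once $S\ge N$. The next result passes this threshold in every degree $d\ge 4$.

**Theorem B.** *Let $F$ be irreducible of degree $d\ge4$, and let $k\ge2$. For $N,S\ge1$,*
$$\#\{n\le N: F(n)=sm^k\text{ for some integers }s,m\text{ with }|s|\le S\}\ll N^\varepsilon S^{77/80}.$$

### Schinzel's conjecture

Let $\mathcal C/\mathbb Q$ be a smooth, projective, geometrically irreducible curve, and let $t\in\mathbb Q(\mathcal C)$ have degree at least 2. For each $n$, choose any $Q_n\in\mathcal C(\overline{\mathbb Q})$ with $t(Q_n)=n$.

**Theorem C.** *There is $c>0$ such that the following hold for all large $N$.*

1. *If $t$ has a finite critical value outside $\mathbb Q$, or if $\overline{\mathbb Q}(\mathcal C)/\overline{\mathbb Q}(t)$ is not abelian, then $[\mathbb Q(Q_1,\dots,Q_N):\mathbb Q]\ge e^{cN}$.*
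2. *In all cases, at least $cN$ of the fields $\mathbb Q(Q_1),\dots,\mathbb Q(Q_N)$ are distinct.*

Part 1 is Schinzel's conjecture, recorded by Dvornicich and Zannier [DZ] in 1994. Its hypothesis is necessary. They proved the bound $e^{cN/\log N}$ in general. They proved the conjecture when some critical value has degree 2 or 3, and for certain monodromy groups when all critical values are rational.

Part 2 is the Weak Diversity Conjecture of Bilu and Luca [BL1], who obtained $N/(\log N)^{1-\eta}$ fields for a small $\eta>0$. Hasson and Obus [HO] proved part 2, and the irrational case of part 1, assuming $abc$.

### Square products

Let $P\in\mathbb Z[x]$ be separable, of degree at least 2, and positive on $\mathbb N$. Let $g$ be completely multiplicative, with independent uniform signs $g(p)$. Put
$$M_r(N)=\mathbb E\Big(\sum_{n\le N}g(P(n))\Big)^r=\#\{n_1,\dots,n_r\le N: P(n_1)\cdots P(n_r)=\square\}.$$

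Chinis and Shala [CS] predicted Gaussian behaviour. De la Bretèche, Wang and Xu [BWX] proved a central limit theorem when all irreducible factors of $P$ have degree at most 3. They left open $M_4$ for $\deg P\ge3$, and the higher moments in every degree. Pylaiev [Py] treated all moments with the $P(n_i)$ restricted to be squarefree. For general $P$, the known bound for $M_2(N)$ was $O(N^{1+\varepsilon})$.

**Theorem D.** *For odd $r$ we have $M_r(N)\ll N^{r/2-\delta_r}$ with $\delta_r>0$. There is $C=C(P)$ such that, for each fixed $h\ge1$,*
$$1+o(1)\le \frac{M_{2h}(N)}{(2h-1)!!\,N^h}\le C^h+o(1).$$
*One may take $C=1$ if*
$$\#\{n\le N: p^2\mid P(n)\text{ for some prime }p>N\}=o(N).\tag{SF}$$
*In particular, all moments are asymptotically Gaussian if the irreducible factors of $P$ have degree at most 3.*

We do not prove (SF), or $C=1$, for general $P$.

### The method

Following Nair, Heath-Brown and Reuss, we factor $n-\theta$ essentially as $\alpha\beta^k$, where $F(\theta)=0$. We then use the real determinant method of Bombieri and Pila [BP]. For Theorem B we use Heath-Brown's approximate form of it [HB2], in which $1/n$ is a small coordinate.

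The usual difficulty in high dimension is that the method produces one unknown hypersurface, on which it must then be repeated. We avoid this by forming determinants from only $j$ of the $d$ conjugates of $(\alpha,\beta)$. Such a determinant is an algebraic integer, and all its conjugates are determinants of the same kind. We therefore obtain a relation for every set of $j$ conjugates at once. This lowers the dimension to $j$ without any study of subvarieties.

## 2. Preliminaries

We first set up the counting of $n$ with $F(n)=sm^k$. We may assume that $F$ has leading coefficient $c>0$. Replacing $F,n,s$ by $c^{d-1}F(x/c)$, $cn$, $c^{d-1}s$ changes only constants, so for these upper bounds we take $F$ monic.

Let $F(\theta)=0$ and $K=\mathbb Q(\theta)$. Subscripts $1,\dots,d$ denote images under the embeddings $K\to\mathbb C$. An integral basis identifies $\mathcal O_K$ with $\mathbb Z^d\subset\mathbb R^d$.

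At the cost of logarithmic factors, we restrict to $N<n\le2N$ with $N$ large, and to $m\asymp B^d$ with $1\le B\le N^{1/k}$. Write
$$A=N/B^k=N^a,\qquad B=N^b,\qquad a+kb=1 .$$
Then $|s|\asymp A^d$.

**Lemma 1** (compare [Re]). *There is a fixed integer $c_0\ge1$ such that, for each such $(n,m)$, there are $\alpha,\beta\in\mathcal O_K$ with*
$$c_0(n-\theta)=\alpha\beta^k,\qquad |\alpha_i|\asymp A,\qquad|\beta_i|\asymp B\qquad(1\le i\le d).$$
*Moreover, $N_{K/\mathbb Q}(\beta)/m$ lies in a fixed finite set.*

*Proof.* We build an ideal $\mathfrak b$ with $\mathfrak b^k\mid(n-\theta)$. If $p\mid m$ and $p\nmid\operatorname{disc}F$, exactly one prime ideal above $p$ divides $n-\theta$, and it has norm $p$. Give it the exponent $v_p(m)$.

If $p\mid \operatorname{disc}F$, let $f_{\mathfrak p}$ denote the residue degrees. Then
$$\sum_{\mathfrak p\mid p}f_{\mathfrak p}\lfloor v_{\mathfrak p}(n-\theta)/k\rfloor\ge v_p(m)-d .$$
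So we can choose exponents $0\le e_{\mathfrak p}\le v_{\mathfrak p}(n-\theta)/k$ with $|\sum f_{\mathfrak p}e_{\mathfrak p}-v_p(m)|\le d$. Thus $N\mathfrak b/m$ lies in a fixed finite set.

Write $\mathfrak{bc}=(\beta)$, with $\mathfrak c$ in a fixed set of integral class representatives. By the unit theorem we may take all $|\beta_i|$ comparable. Choose $c_0$ divisible by every $\mathfrak c^k$, and put $\alpha=c_0(n-\theta)/\beta^k$. ∎

For each $n$ being counted, fix one $m$ and one pair $(\alpha,\beta)$. We call the result a *solution*.

Fix a small $\eta>0$. Let $a',b'$ be the least multiples of $\eta$ strictly exceeding $a,b$. The auxiliary degrees below depend on $B$ only through $(a',b')$, which takes finitely many values. Hence all constants are uniform in $B$.

**Lemma 2.** *Fix $R,\ell\ge1$ and $\lambda_1,\dots,\lambda_\ell>0$. Let $g_1,\dots,g_R$ be holomorphic near the closed unit polydisc in $\mathbb C^\ell$, with $|g_i|\le G_i$ on it. If the points $z^{(1)},\dots,z^{(R)}$ satisfy $z_\nu\ll N^{-\lambda_\nu}$, then for large $N$*
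$$\det\big(g_i(z^{(l)})\big)\ll G_1\cdots G_R\,N^{-\Sigma}.$$
*Here $\Sigma$ is the sum of the $R$ smallest values, with multiplicity, of $\lambda\cdot e$ for $e\in\mathbb Z_{\ge0}^\ell$. As $R\to\infty$,*
$$\Sigma\sim\frac{\ell}{\ell+1}\,R\,(\ell!\,R\,\lambda_1\cdots\lambda_\ell)^{1/\ell}.$$

*Proof.* Normalize $G_i=1$, so the Taylor coefficients have modulus at most 1. Truncate the series at a bounded degree, with error $O(N^{-\Sigma})$. By the Cauchy–Binet formula, the truncated determinant is a bounded combination of determinants formed from $R$ distinct monomials $z^e$. Each of these is $O(N^{-\Sigma})$. The asymptotic follows from $\#\{e:\lambda\cdot e\le V\}\sim V^\ell/(\ell!\prod\lambda_\nu)$. ∎

Say that a complex algebraic set has *bounded degree* if the degrees of its irreducible components have sum $O(1)$. Such a set is cut out by polynomials of degree $O(1)$. The next lemma is standard.

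**Lemma 3.** *Let $Z\subset\mathbb C^\ell$ have bounded degree and dimension at most $j$. For $H'\le H$, the real points of $Z$ in a cube of side $H$ can be covered by $O((H/H')^j)$ cubes of side $H'$.*

*Proof.* Take a generic translate of the grid of mesh $H'$, so that $Z$ misses all grid flats of codimension greater than $j$. If a closed cell meets $Z$, take a face of least dimension that meets $Z$, and let $\Pi$ be the real flat it spans. The relative interior of that face contains a whole connected component of $Z\cap\Pi$.

There are $O((H/H')^j)$ relevant flats. For each, $Z\cap\Pi$ has $O(1)$ components by the Milnor–Thom bound. Each face belongs to at most $2^\ell$ cells. ∎

Now let $X,Y_1,\dots,Y_d$ be indeterminates, and put $U_i=c_0(X-\theta_i)Y_i^{-k}$. For $I\subset\{1,\dots,d\}$, an *$I$-monomial* is an expression
$$X^e\prod_{i\in I}U_i^{u_i}Y_i^{v_i},\qquad e,u_i,v_i\ge0,\quad\text{with }u_i=0\text{ or }v_i<k\text{ for each }i .$$
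The exponent $v_i-ku_i$ of $Y_i$ determines $(u_i,v_i)$. So distinct $I$-monomials are linearly independent over $\mathbb C$. At a solution, that is, at $(X,Y_i)=(n,\beta_i)$, the monomial takes the value $n^e\prod\alpha_i^{u_i}\beta_i^{v_i}$. This is an algebraic integer.

**Lemma 4.** *Fix $1\le j\le d$ and a set of $R$ exponent vectors as above, invariant under permutations of the $j$ pairs $(u_i,v_i)$. It defines $R$ monomials for each $I$ of size $j$. Let $\mathcal S$ be a set of solutions.*

*Suppose that, for every such $I$ and every $R$ members of $\mathcal S$, the determinant of values has modulus less than 1. Then all these determinants vanish, and the points $(n,\beta)$ of $\mathcal S$ lie on an algebraic set of bounded degree and dimension at most $j$.*

*Proof.* Each determinant is an algebraic integer. An automorphism of $\overline{\mathbb Q}$ permutes the embeddings of $K$. It therefore sends the determinant for $I$, up to sign, to the determinant for another set $I'$ and the same solutions. Thus all conjugates have modulus less than 1, and the determinant is zero.

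Hence, for each $I$, a nontrivial combination of the $R$ monomials vanishes on $\mathcal S$. Clearing denominators gives a nonzero polynomial $G_I(X,(Y_i)_{i\in I})$ of bounded degree. By Bézout's theorem, the common zero set of the $G_I$ has bounded degree.

Consider an irreducible component of this set. If $X$ is constant on it, it contains at most one solution, and we replace it by that point or discard it. Otherwise its dimension is at most $j$. Indeed, in larger dimension $X$ and some $j$ of the $Y_i$ would be algebraically independent on it, contradicting $G_I=0$.

Finally, the coordinates $\beta_i$ differ from the integral basis coordinates by an invertible linear map. ∎

## 3. Proof of Theorem A

**Proposition 5.** *If $B^{dk}\gg N$, the number of solutions is $O(N^{E+\varepsilon})$, where*
$$E=b+\sum_{j=1}^d\min\big(b,(ab)^{j/(j+1)}\big).$$

*Proof.* Attach to each solution the point $(n/N,\beta/B)$, which lies in a bounded region of $\mathbb R^{d+1}$. For $1\le j\le d$, put $\lambda_j=(a'b')^{j/(j+1)}+\eta$.

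*Claim.* The points in any cube of side $N^{-\lambda_j}$ lie on an algebraic set of bounded degree and dimension at most $j$.

Let $|I|=j$. Give an $I$-monomial the weight $e+\sum(a'u_i+b'v_i)$, and use all $I$-monomials of weight at most $T$. For one index $i$, the number of allowed pairs $(u_i,v_i)$ of weight at most $w$ is $\gamma w+O(1)$, where
$$\gamma=\frac1{b'}+\frac k{a'}=\frac{a'+kb'}{a'b'}\ge\frac1{a'b'} .$$
So, as $T\to\infty$, the number $R$ of monomials and the sum $W$ of their weights satisfy
$$R\sim\frac{\gamma^jT^{j+1}}{(j+1)!},\qquad W\sim\frac{j+1}{j+2}RT .$$

Fix a solution $(n^*,\beta^*)$ in the cube, and substitute
$$X=n^*(1+z_0/2),\qquad Y_i=\beta_i^*(1+z_i/2)\quad(i\in I).$$
On the unit polydisc we have $X\ll N$, $|Y_i|\asymp B$ and $U_i\ll A$. So a monomial of weight $w$ is $O(N^w)$ there. The solutions in the cube have all coordinates $z_\nu\ll N^{-\lambda_j}$.

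By Lemma 2, each determinant is $O(N^{W-\Sigma})$, with
$$\Sigma\sim\frac{j+1}{j+2}RT\cdot\lambda_j\gamma^{j/(j+1)} .$$
Since $\lambda_j\gamma^{j/(j+1)}>1$, we can fix $T$ so that $\Sigma>W$. For large $N$, Lemma 4 now proves the claim.

Put $\mu_0=b$ and $\mu_j=\min(b,\lambda_j)$, so that $\mu_d\le\dots\le\mu_0$. Start by covering the points with $O(N^{(d+1)\mu_d})$ cubes of side $N^{-\mu_d}$.

For $j=d,\dots,1$, the points in a cube of side $N^{-\mu_j}$ can be covered by $O(N^{j(\mu_{j-1}-\mu_j)})$ cubes of side $N^{-\mu_{j-1}}$. This is trivial if $\mu_j=b$. Otherwise it follows from the claim and Lemma 3. We end with $O(N^{E'})$ cubes of side $1/B$, where
$$E'=(d+1)\mu_d+\sum_{j=1}^d j(\mu_{j-1}-\mu_j)=\sum_{j=0}^d\mu_j\le E+O(\eta^{1/2}).$$

Each final cube allows $O(1)$ values of $\beta$, and hence $O(1)$ values of $m$. Each $m$ allows $O(\rho(m^k)(1+N/m^k))=O(N^\varepsilon)$ values of $n$. Taking $\eta$ small completes the proof. ∎

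We check that either hypothesis of Theorem A gives $E\le E_0(d,k)<1$.

*Under (i).* We have $b\le1/k$ and $ab\le1/(4k)$. Put $L=\log(4d)>2$. Bound the minimum below by 4 when $i\le L$, and by $e^{L/i}\le1+2L/i$ when $i>L$. This gives
$$4kE\le\sum_{i=1}^{d+1}\min\big(4,(4k)^{1/i}\big)\le d+1+3L+2L\log\frac{d+1}2 .$$
Since $\log\frac{d+1}2\le L-\log6$, the right side is less than $d+2L^2\le4k$.

*Under (ii).* Write $a=(1-\tau)/2$. Then $2kb=1+\tau$ and $4kab=1-\tau^2$. Hence
$$4kE\le4+4\tau+\sum_{i=3}^{d+1}(4k)^{1/i}(1-\tau^2)^{1-1/i}.$$
For $i\ge3$ we have $(1-\tau^2)^{1-1/i}\le1-(1-1/i)\tau^2$ and $(1-1/i)(4k)^{1/i}\ge1$. Therefore
$$4kE\le4+4\tau-(d-1)\tau^2+\sum_{i=3}^{d+1}(4k)^{1/i}\le\frac{4d}{d-1}+\sum_{i=3}^{d+1}(4k)^{1/i}<4k .$$

Now return to the original $F$ and sum over the dyadic ranges. Only $O(N^{E_0+\varepsilon})$ integers $n\le N$ have $m^k\mid F(n)$ for some $m>N^{1/k}$. The number of $k$-free values is
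$$\sum_m\mu(m)\,\#\{n\le N:m^k\mid F(n)\}.$$
By the divisor bound, the terms $m>N^{1/k}$ contribute $O(N^{E_0+2\varepsilon})$. The remaining terms contribute
$$\sum_{m\le N^{1/k}}\mu(m)\rho(m^k)\Big(\frac N{m^k}+O(1)\Big)=N\prod_p\Big(1-\frac{\rho(p^k)}{p^k}\Big)+O(N^{1/k+\varepsilon}).$$
This proves Theorem A. ∎

## 4. Proof of Theorem B

This time we subdivide the range of $\alpha$, and not that of $n$. Put $\lambda=0.85a'$, and cover the points $\alpha/A$ by $O(N^{d\lambda})$ cubes of side $N^{-\lambda}$.

Fix a cube, and a solution in it with $\alpha=\alpha^*$. Fix $c_1>2\max|\theta_i|$, and introduce coordinates by
$$z_0=c_1/n,\qquad \alpha_i=\alpha_i^*(1+z_i/2).$$
Solutions in the cube have $z_0\ll N^{-1}$ and $z_i\ll N^{-\lambda}$. With principal branches,
$$\beta_i=\kappa_i\,n^{1/k}(1-\theta_iz_0/c_1)^{1/k}(1+z_i/2)^{-1/k},\qquad \kappa_i^k=c_0/\alpha_i^*\ll1.\tag{1}$$
Split the solutions into at most $k^d$ classes according to $(\kappa_1,\dots,\kappa_d)$, and work in one class.

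**The number of values of $\alpha$.** For $|I|=3$, use the $I$-monomials with
$$0\le e\le T,\qquad \sum u_i\le4T/a',\qquad 0\le v_i<k,\qquad k\mid\sum v_i ,$$
where $T$ is an integer. As $T\to\infty$, their number is $R\sim k^2T(4T/a')^3/6$, and the mean of $a'\sum u_i$ over them is asymptotic to $3T$.

The number $e+\frac1k\sum v_i$ is an integer at most $T+2$. So, by (1), the value of a monomial is $n^{T+2}$ times a holomorphic function of $(z_0,(z_i)_{i\in I})$. That function is $O(N^{a'\sum u_i})$ on the unit polydisc.

Apply Lemma 2 with the exponents $(1,\lambda,\lambda,\lambda)$. Every determinant is $O(N^{W-\Sigma})$, where
$$W\sim4RT,\qquad \Sigma\sim\tfrac45R\,(24R\lambda^3)^{1/4}\sim4RT\cdot\tfrac45\,(0.85^3k^2)^{1/4}.$$
Now $0.85^3k^2\ge2.4565>(5/4)^4$. So we can fix $T$ with $\Sigma>W$.

By Lemma 4, the points $(n,\beta)$ lie on an algebraic set of bounded degree and dimension at most 3. The same is true of their images $\alpha$ under the rational map $(U_1,\dots,U_d)$. These images are lattice points in a cube of side $AN^{-\lambda}\le N^{0.15a'}$. By Lemma 3 there are $O(N^{0.45a'})$ of them.

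Since $d\ge4$, the total number of values of $\alpha$, over all cubes and classes, is
$$\ll N^{(0.85d+0.45)a'}\le N^{(77/80)da'}\ll S^{77/80}N^{d\eta}.$$

**Each $\alpha$ occurs $O(1)$ times.** Consider the solutions in one class with a given $\alpha$. Use the monomials above with $T=1$ and all $u_i=0$, so that $R=2k^2\ge8$. Only $z_0$ varies. Lemma 2 with $\ell=1$ bounds each determinant by
$$O(N^{3R-R(R-1)/2})=o(1).$$

By Lemma 4 these determinants vanish. Hence there is a nontrivial relation
$$\sum c_{e,v}\,n^e\beta_1^{v_1}\beta_2^{v_2}\beta_3^{v_3}=0\qquad(e\le1,\ 0\le v_i<k)$$
satisfied by all these solutions.

The $\theta_i$ are distinct. By Kummer theory, the equations $Y_i^k=c_0(X-\theta_i)/\alpha_i$ for $i\le3$ therefore define a field of degree $k^3$ over $\mathbb C(X)$. The element $\sum c_{e,v}X^eY^v$ is nonzero in this field. Its norm is a nonzero polynomial in $X$ of bounded degree, and it vanishes at every $n$ in question. So there are $O(1)$ such $n$.

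Summing over the dyadic ranges and taking $\eta$ small proves Theorem B. ∎

Since $1.03\cdot77/80<0.992$, we obtain in particular
$$\#\{n\le N:F(n)=sm^k\text{ for some }s\ll N^{1.03}\}\ll N^{0.992}\qquad(d\ge4).\tag{2}$$

## 5. Proof of Theorem C

Bilu and Luca [BL2] proved part 2 in the case excluded from part 1. In the other cases part 2 follows from part 1, since the fields $\mathbb Q(Q_n)$ have bounded degree. We prove part 1 by refining the ramification argument of [DZ].

Let $G$ be the Galois group of the normal closure of $\mathbb Q(\mathcal C)/\mathbb Q(t)$, and let $\Gamma=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. For noncritical $n$, the group $G$ acts faithfully and transitively on the fibre $t^{-1}(n)$. The group $\Gamma$ acts on this fibre through a specialization map $\varphi_n:\Gamma\to G$.

Call $n$ *good* if it is noncritical and $\varphi_n$ is onto. By Hilbert's irreducibility theorem [Se, Ch. 9], all but $o(N)$ integers $n\le N$ are good.

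Let $F_1,\dots,F_r\in\mathbb Z[x]$ be the primitive minimal polynomials of the finite critical values, and put $\Phi=\prod F_i$. Let $\sigma_i\neq1$ generate an inertia subgroup of $G$ above a root of $F_i$. We use the specialization inertia theorem ([Be, Proposition 4.2]; see also [Le]), applied over the constant field of the normal closure:

> For all sufficiently large primes $p$ and all noncritical $n\in\mathbb Z$, the map $\varphi_n$ is unramified at $p$ unless $p\mid\Phi(n)$. If $v=v_p(F_i(n))>0$, the image of an inertia group at $p$ is conjugate in $G$ to $\langle\sigma_i^v\rangle$.

Let $H(p)$ be the closed normal subgroup of $\Gamma$ generated by the inertia groups at $p$.

**Lemma 6.** *Suppose that $\mathcal N\subset[1,N]$ is a set of $\gg N$ good integers. Suppose that each $n\in\mathcal N$ has a normal subgroup $H_n\subset\Gamma$ such that $\varphi_n(H_n)\ne1$, while $\varphi_{n'}(H_n)=1$ for all but $O(1)$ elements $n'\in\mathcal N$. Then $[\mathbb Q(Q_1,\dots,Q_N):\mathbb Q]\ge e^{cN}$ for some $c>0$.*

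*Proof.* Join distinct $n,n'$ if $\varphi_{n'}(H_n)\ne1$ or $\varphi_n(H_{n'})\neq 1$. This graph has $O(|\mathcal N|)$ edges, so it has an independent set $\mathcal N'$ of size $\gg N$.

A nontrivial normal subgroup of a faithful transitive permutation group has no common fixed point. So, for $n\in\mathcal N'$, the group $H_n$ moves $Q_n$ and fixes $Q_{n'}$ for every other $n'\in\mathcal N'$. Adjoining these points one at a time therefore at least doubles the degree at each step. ∎

**Case 1: some $F=F_i$ has degree $d\ge2$.** For $d=2,3$ the result is [DZ, I, Theorem 2(b)], so let $d\ge4$. Let $k\ge2$ be the order of $\sigma_i$, and write $|F(n)|=s(n)m^k$ with $s(n)$ $k$-free. By (2),
$$\sum_{n\le N,\ n\text{ good}}\log s(n)\ge(1.03-o(1))N\log N .$$
The primes $p\le N$ contribute at most
$$\sum_{p\le N}\log p\sum_{j=1}^{k-1}\rho(p^j)\Big(\frac N{p^j}+1\Big)=(1+o(1))N\log N,$$
by the prime ideal theorem.

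Since $\log s(n)\ll\log N$, there are $\gg N$ good $n\le N$ for which $s(n)$ has a prime factor $p_n>N$. Take $H_n=H(p_n)$. As $k\nmid v_{p_n}(F(n))$, we have $\varphi_n(H_n)\ne1$. Also $p_n\mid\Phi(n')$ for at most $\deg\Phi$ integers $n'\le N$. So Lemma 6 applies.

**Case 2: all $F_i$ are linear.** By hypothesis, the geometric monodromy group is then nonabelian. It is generated by the images of suitable loops around the finite critical values, and we take these images as the $\sigma_i$. Two of them, say $\sigma_1$ and $\sigma_2$, do not commute.

For $i=1,2$ and large $N$, a nonzero value $F_i(n)$ with $n\le N$ has at most one prime factor in $(N^{0.55},N]$, counted with multiplicity. The number of $n\le N$ for which it has one is
$$\sum_{N^{0.55}<p\le N}\Big(\frac Np+O(1)\Big)=\Big(\log\frac{20}{11}+o(1)\Big)N>0.59N .$$
So at least $N/6$ good integers $n\le N$ have primes $p_n\,\|\,F_1(n)$ and $q_n\,\|\,F_2(n)$ in this interval. These two primes are distinct for large $N$.

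Take the commutator subgroup $H_n=[H(p_n),H(q_n)]$. The groups $\varphi_n(H(p_n))$ and $\varphi_n(H(q_n))$ are normal in $G$, so they contain $\sigma_1$ and $\sigma_2$ respectively. Hence $\varphi_n(H_n)\ne1$.

If $\varphi_{n'}(H_n)\ne1$, then $\varphi_{n'}$ is ramified at both primes, so $p_nq_n\mid\Phi(n')$. Since $p_nq_n>N$, this holds for at most $(\deg\Phi)^2$ integers $n'\le N$. Lemma 6 applies again. ∎

## 6. Proof of Theorem D

Now let $s(n)$ be the product of the primes dividing $P(n)$ to an odd power, so that $g(P(n))=g(s(n))$. We quote three results.

- **(a)** For each $s$, there are $O(N^\varepsilon)$ integers $n\le N$ with $s(n)=s$. See [BWX, Lemmas 3.2 and 3.3], which rest on Pell equations and a theorem of Evertse and Silverman.
- **(b)** If all irreducible factors of $P$ have degree at most 3, then only $O(N^{13/14})$ integers $n\le N$ have $m^2\mid P(n)$ for some $m>N^{1/2}$. See [BWX, Proposition 3.6], which rests on [Re]. In particular, (SF) holds for such $P$.
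- **(c)** The equation $uP(n)=vP(n')$ has $O(V^2N^{1/2+\varepsilon})$ solutions with $n,n'\le N$ and $1\le u<v\le V$. See [WX, Lemma 2.7].

**Step 1: removing small squarefree parts.** Let
$$\mathcal E=\{n\le N:s(n)\le N^{1.03}\},\qquad \mathcal G=\{1,\dots,N\}\setminus\mathcal E .$$
We claim that $|\mathcal E|\ll N^{0.992}$.

Suppose $P$ has an irreducible factor $F$ of degree at least 4. The values $F(n)$ and $(P/F)(n)$ have bounded greatest common divisor. So the squarefree part of $F(n)$ is $O(s(n))$, and (2) applies.

Otherwise, note that every $n\in\mathcal E$ with $n>N^{0.9}$ has $m^2\mid P(n)$ for some $m>N^{1/4}$. The range $m\le N^{1/2}$ contributes $O(N^{3/4+\varepsilon})$, and (b) handles the rest. This proves the claim.

For real coefficients supported on squarefree $s$, Bonami's inequality [Bo] states that
$$\Big\|\sum_s c_sg(s)\Big\|_r^2\le\sum_s(r-1)^{\omega(s)}c_s^2\qquad(r\ge2).$$
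Together with (a), it gives $\|\sum_{n\in\mathcal E}g(P(n))\|_r\ll N^{0.497}$.

By Hölder's inequality, it now suffices to prove the upper bounds of Theorem D with all variables in $\mathcal G$. The lower bound comes from tuples whose entries are equal in pairs.

**Step 2: reduction to pairs.** This step is in the spirit of [WX], [BWX] and [Py]. Call $n,n'\in\mathcal G$ *partners* if
$$\max(s(n),s(n'))\le N^{0.01}\gcd(s(n),s(n')).$$
Let $w(n)$ be the number of partners of $n$, including $n$ itself, and put $\mathcal W=\sum_{n\in\mathcal G}w(n)$.

Suppose that $n_1,\dots,n_r\in\mathcal G$ give a square product. For each prime $p$, pair off the indices $i$ with $p\mid s(n_i)$. This produces positive integers $u_{ij}=u_{ji}$ with
$$s(n_i)=\prod_{j\ne i}u_{ij}.$$
Fix dyadic ranges $D_{ij}\le u_{ij}<2D_{ij}$. There are $O(N^\varepsilon)$ such patterns.

Given an ordering $\prec$ of the indices, put $L_i=\prod_{j\prec i}D_{ij}$ and $L_i'=\prod_{j\succ i}D_{ij}$. Choose the $n_i$ in this order. Once the earlier variables are known, the $u_{ij}$ with $j\prec i$ have $O(N^\varepsilon)$ possibilities, and their product divides $P(n_i)$. So the number $Z$ of tuples with this pattern satisfies
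$$Z\ll N^\varepsilon\prod_i(1+N/L_i).$$

The reverse ordering gives the same bound with $L_i'$. Since $L_iL_i'\gg N^{1.03}$, multiplying the two bounds gives
$$Z^2\ll N^{2\varepsilon}\prod_{i=1}^r\Big(N^{0.97}+\frac N{\min(L_i,L_i')}\Big).$$

Put $\xi=1/(100r)$, and call the edge $ij$ *heavy* if $D_{ij}\ge N^\xi$. Every index lies on a heavy edge. If some index lies on two, place it between the two neighbours in the ordering. This gives $Z\ll N^{r/2-\xi/2+\varepsilon}$.

In every other pattern, the heavy edges form a perfect matching. Matched variables are then partners, because $(2N^\xi)^{r-2}\le N^{0.01}$ for large $N$. The number of tuples in $\mathcal G^r$ with square product is therefore $O(N^{r/2-\xi/3})$ for odd $r$. For $r=2h$ it is at most
$$(2h-1)!!\,\mathcal W^h+O(N^{h-\xi/3}).\tag{3}$$

**Step 3: there are few partners.** We show that
$$\sum_{n\in\mathcal G}w(n)^2\ll N.\tag{4}$$
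Let $J(n)$ be the least integer $J\ge1$ for which the primes $p\le N^{1/J}$ dividing $P(n)$ have product at most $N^{0.01}$.

Only $O(J(n))$ primes larger than $N^{1/J(n)}$ divide $P(n)$. If $n'$ is a partner of $n$, those among them that divide $P(n')$ have product greater than $N^{1.01}$. So $n'$ is determined by this set of primes and a root of $P$ modulo each. Hence $w(n)\le C_1^{J(n)}$ for some $C_1=C_1(P)$.

Fix $J$, and put $y=N^{1/J}$. If $J(n)>J$, then $y\ge2$ and
$$\Lambda(n):=\sum_{p\le y,\ p\mid P(n)}\frac{\log p}{\log y}>\frac J{100}.$$
Let $\Lambda^*$ be the corresponding random sum, in which each $p\le y$ is included independently with probability $\rho(p)/p$. A product $q$ of at most $J$ primes up to $y$ satisfies $q\le N$, so it divides $P(n)$ for at most $2N\rho(q)/q$ integers $n\le N$. Expanding the power gives
$$\sum_{n\le N}\Lambda(n)^J\le2N\,\mathbb E(\Lambda^*)^J .$$

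For any fixed $z>0$, Mertens' estimate gives
$$\mathbb E(\Lambda^*)^J\le \frac{J!}{z^{J}}\,\mathbb Ee^{z\Lambda^*}\le \frac{J!}{z^{J}}\exp\Big(e^z\sum_{p\le y}\frac{\rho(p)\log p}{p\log y}\Big)\ll_z \frac{J!}{z^{J}} .$$
Thus $\#\{n\le N:J(n)>J\}\ll_zN(100/z)^J$, uniformly in $J$. Taking $z=200C_1^2$ proves (4).

It follows that $\mathcal W\le C(P)N$. With (3), this proves the unconditional assertions.

**Step 4: the constant under (SF).** First, all but $o(N)$ integers $n\le N$ satisfy $P(n)/s(n)\le N^{0.01}$. Indeed, if $m^2=P(n)/s(n)$ is larger, then $m$ has one of the following:

- a prime factor exceeding $N$, which happens for $o(N)$ integers $n$ by (SF);
- a prime factor in $(N^{0.001},N]$, which happens for $O(N/\log N)$ integers $n$;
- a divisor in $(N^{0.001},N^{0.002}]$, which happens for $O(N^{0.999+\varepsilon})$ integers $n$.

By (4) and the Cauchy–Schwarz inequality, pairs involving an exceptional integer contribute $o(N)$ to $\mathcal W$.

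Every other pair of partners satisfies $uP(n)=vP(n')$ with $1\le u,v\le N^{0.02}$. By (c), the case $u\ne v$ contributes $O(N^{0.55})$. The case $u=v$ contributes at most $N+O(1)$, since $P$ is eventually increasing. Hence $\mathcal W\le(1+o(1))N$, and (3) gives $C=1$. ∎
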